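\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\class}[1]{\ensuremath{\mathbf{#1}}}
\renewcommand{\P}{\class{P}}
\newcommand{\NP}{\class{NP}}
\newcommand{\PH}{\class{PH}}
\newcommand{\PSPACE}{\class{PSPACE}}
\newcommand{\EXP}{\class{EXP}}
\newcommand{\ZPP}{\class{ZPP}}
\newcommand{\StP}{\class{S_2^P}}
\newcommand{\PitP}{\class{\Pi_2^P}}
\newcommand{\prSBP}{\class{prSBP}}
\newcommand{\prAM}{\class{prAM}}
\newcommand{\GV}{\textnormal{\textsc{GapValue}}}
\newcommand{\GC}{\textnormal{\textsc{GapCover}}}
\newcommand{\SSE}{\textnormal{\textsc{SSE}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\mass}{\mathrm{mass}}
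\newcommand{\slack}{\mathrm{slack}}
\newcommand{\lie}{\mathrm{lie}}
\newcommand{\rest}{\mathrm{rest}}
\newcommand{\cost}{\mathrm{cost}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{THEOREM}{Theorem}
\newtheorem{COROLLARY}[THEOREM]{Corollary}
\newtheorem{PROPOSITION}[THEOREM]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\title{Upper and Lower Bounds for\\ Approximating Succinct Zero-Sum Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fortnow, Impagliazzo, Kabanets, and Umans (Computational Complexity, 2008) studied zero-sum games whose payoff matrix is given by a Boolean circuit. They showed that approximating the value \emph{additively} is complete for the promise version of $\StP$. They placed \emph{multiplicative} approximation between the second level of the polynomial hierarchy and $\PSPACE$.

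We close this gap: approximating the value within a factor of $2$, or even $2^{s^{1-\delta}}$ for circuits of size $s$, is $\PSPACE$-complete. The proof writes the sum-check protocol as a packing program. It analyses the program by an averaging argument.

We also obtain the following results.
\begin{itemize}
\item Approximating an explicit $N\times N$ game, or a positive linear program, within a factor of $2$ takes time $(\log N)^{1/4-o(1)}$ on a concurrent-write PRAM with polynomially many processors. This bound is unconditional.
\item The hardness comes from small values. The descent through averages that Hirsch and Volkovich (2025) used for the Linear Ordering Principle approximates a value $v$ deterministically in time $\poly(s,1/v)$ with an approximate counting ($\prSBP$) oracle.
\item The factor cannot be raised to $2^{\Omega(s)}$ unless $\PSPACE=\PH$.
\end{itemize}
\end{abstract}

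\tableofcontents

\section{Introduction}

The minimax theorem assigns a value to every two-player zero-sum game, and linear programming computes this value in time polynomial in the size of the payoff matrix. In complexity theory the matrix is often exponentially large and is described by a circuit. The players may be, for example, two provers who defend opposite answers. The difficulty of such a \emph{succinct} game depends on how precisely one wants to know its value.

\subsection{Background}

\subsubsection{Succinct Games and Symmetric Alternation}

Computing the value of a succinct game exactly is $\EXP$-complete \cite{FKS95}. Additive approximation is much easier, because both players have nearly optimal strategies of polynomial support \cite{LY94}. Fortnow et al.\ \cite{FIKU08} proved that it is complete for the promise version of the symmetric alternation class $\StP$, and found such strategies in $\ZPP^{\NP}$. Chakaravarthy and Roy \cite{CR11} later gave a deterministic algorithm with a $\prAM$ oracle.

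An additive approximation says nothing about a value that is exponentially small. Such values are common: the reciprocal of the value is the fractional covering number of the matrix, which may be exponentially large. For multiplicative approximation, Fortnow et al.\ observed that the problem is in $\PSPACE$, by the parallel algorithm of Luby and Nisan \cite{LN93}. In the other direction, even deciding whether the value is positive is $\PitP$-complete. To the best of our knowledge, these have remained the best bounds. In particular, it was consistent with them that the problem lies in the polynomial hierarchy, as approximate counting does \cite{Sto85}.

\subsubsection{Positive Linear Programs in Parallel}

The same question has a scaled-down form, in which an $N\times N$ matrix is given explicitly. Computing its value is a \emph{positive} (packing or covering) linear program. Solving such programs exactly is $\P$-complete \cite{TX98}, while approximating them takes polylogarithmic parallel time \cite{LN93}.

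Kuhn, Moscibroda, and Wattenhofer \cite{KMW16} proved lower bounds for \emph{distributed} approximation algorithms, where information travels only along the nonzero entries of the matrix. Their argument does not apply to machines with shared memory. The usual reduction from parity does not apply either, since approximate counting has constant-depth circuits. We know of no earlier superconstant lower bound for constant-factor approximation in this model.

\subsection{Approximation as a Promise Problem}

For a circuit $C$ with $2n$ inputs, let $\val(C)$ be the value of the $2^n\times2^n$ game in which the row player receives $C(i,j)\in\bits$. The promise problem $\GV_\gamma$ asks, given $C$ and a rational $v>0$, to distinguish
\[
\val(C)\ge v \qquad\text{from}\qquad \val(C)\le v/\gamma .
\]
The factor $\gamma$ may depend on $C$. An algorithm that uses a promise problem as an oracle must be correct whatever the oracle answers outside the promise, as in \cite{CR11,HV25}.

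\subsection{Our Contribution}

\subsubsection{A New Lower Bound for Succinct Games}

Our main result determines the complexity of multiplicative approximation.

\begin{THEOREM}\label{THM:main}
Let $0<\delta\le1$, and let $1+1/|C|\le\gamma\le 2^{|C|^{1-\delta}}$. Then $\GV_\gamma$ is $\PSPACE$-complete under polynomial-time many-one reductions.
\end{THEOREM}

The same circuit describes an instance of Set Cover. The columns are the elements, and row $i$ is the set $\{j: C(i,j)=1\}$. Let $\tau(C)$ be the size of a smallest cover. The problem $\GC_\gamma$ asks, given $C$ and a rational $K>0$, to distinguish $\tau(C)\le K$ from $\tau(C)\ge\gamma K$.

\begin{COROLLARY}\label{COR:cover}
Let $0<\delta<1$. For circuits with $2n$ inputs, and $2(n+1)\le\gamma\le2^{|C|^{1-\delta}}$ on all large $C$, the problem $\GC_\gamma$ is $\PSPACE$-complete.
\end{COROLLARY}

\subsubsection{An Unconditional Parallel Lower Bound}

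Scaling the reduction down gives a lower bound that needs no assumption. The circuits below have AND, OR, and XOR gates of unbounded fan-in, and negations are free.

\begin{THEOREM}\label{THM:parallel}
Let $0<\delta\le1$ and $c\ge1$. For every large $n$ there is $v>0$ with the following property. Suppose that a circuit with at most $2^{n^c}$ gates reads a $2^n\times2^n$ Boolean matrix $M$, and distinguishes $\val(M)\ge v$ from $\val(M)\le v/2^{n^{1-\delta}}$. Then its depth is
\[
\Omega\bigl(n^{\delta/4}/\log^{5/4}n\bigr).
\]
\end{THEOREM}

Consider a concurrent-write PRAM with $\poly(N)$ processors and words of $O(\log N)$ bits. Its first $T$ steps can be simulated by a circuit of depth $O(T)$ and size $T\cdot\poly(N)$ \cite{SV84}. Taking $\delta=1$, we see that such a machine needs time $(\log N)^{1/4-o(1)}$ to approximate a positive linear program within a factor of $2$. We do not expect the exponent $1/4$ to be tight.

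\subsubsection{Upper Bounds for Large Values and Large Factors}

The games in Theorem~\ref{THM:main} have exponentially small values. When the value is large, approximate counting suffices.

\begin{THEOREM}\label{THM:upper}
Given $C$ and $0<\eps\le1$, a deterministic algorithm with a $\prSBP$ oracle finds $\eps$-optimal strategies for both players and a number $U$ with $\val(C)\le U\le\val(C)+\eps$. It runs in time $\poly(|C|,1/\eps)$.
\end{THEOREM}

Since $\prSBP\subseteq\prAM$, this strengthens the result of \cite{CR11}. With $\eps=v/4$, it solves $\GV_2$ in time polynomial in the input length and $1/v$. By Theorem~\ref{THM:main}, the dependence on $1/v$ cannot be removed unless $\PSPACE=\PH$. Games of value $0$ or $1$ give $\StP\subseteq\P^{\prSBP}$ as a by-product; this inclusion was asked about in \cite{HV25}.

Finally, the factor in Theorem~\ref{THM:main} is close to the largest possible. This follows from a known distributed algorithm \cite{KW05}, and we include the short argument.

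\begin{PROPOSITION}\label{PROP:PH}
For every $\eps>0$, some language in $\PH$ solves $\GV_\gamma$ with $\gamma=2^{\eps n}$.
\end{PROPOSITION}

Figure~\ref{fig:main} summarizes the results.

\begin{figure}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
Threshold $v$ & Factor $\gamma$ & Complexity of $\GV_\gamma$ & \\
\hline
at least $1/\poly(|C|)$ & $2$ & in $\P^{\prSBP}$ & Theorem~\ref{THM:upper}\\
arbitrary & from $2$ to $2^{|C|^{1-\delta}}$ & $\PSPACE$-complete & Theorem~\ref{THM:main}\\
arbitrary & $2^{\eps n}$ & in $\PH$ & Proposition~\ref{PROP:PH}\\
\hline
\end{tabular}
\caption{Multiplicative approximation of succinct games.}\label{fig:main}
\end{figure}

\subsection{Our Techniques}

\subsubsection{Descent Through Averages}

Hirsch and Volkovich \cite{HV25} find the minimum of a succinct linear order as follows. They attach an average (the average rank) to a set of strings and split the set by one coordinate. Some part has an average no larger than that of the whole, so they move to that part and repeat. A loss of $1+1/\poly$ per coordinate is harmless. Tensor powers make this precision equivalent to a constant factor. This is a form of the method of conditional expectations that needs only multiplicative estimates.

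We use the idea in Theorem~\ref{THM:upper}, where it replaces the sampling step in the self-play method of Grigoriadis and Khachiyan \cite{GK95}. In Theorems~\ref{THM:main} and~\ref{THM:parallel} we build a program whose feasible solutions are controlled by an averaging argument that resembles such a descent. This gives a gap of $1+1/\poly$, which tensor powers then amplify.

\subsubsection{Sum-Check as a Packing Program}

The difficulty in the lower bound is that a packing program has a single objective. A solution may give up on a tiny part of the program at almost no cost. A direct encoding of a quantified formula therefore has no gap, since one leaf of the formula can decide its value.

We encode the interactive proof for $\PSPACE$ \cite{LFKN92,Sha92,She92} instead. Every node in the tree of challenges may spread one unit of mass over the messages of the prover. The constraints forbid a node and its child to put more than one unit on messages that contradict each other. The objective is the mass along a random path. A lie at a node contradicts the truth at almost all of its children. Each of these must either continue the lie or give up mass, and the leaves cannot lie.

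The closest earlier arguments that we know concern no-signaling provers. Ito, Kobayashi, and Matsumoto \cite{IKM09} showed that two such provers suffice for $\PSPACE$, by following the consistency of distributions from round to round. Ito \cite{Ito10} and Holden and Kalai \cite{HK20} used packing and covering programs for the matching upper bounds. Constraints that exclude conflicting answers go back to \cite{FGLSS96}. Our program needs packing constraints only, and this is what makes it a game with nonnegative payoffs.

\subsection{Organization of the Paper}

Section~\ref{sec:defs} contains the definitions and the results that we quote. Section~\ref{sec:hard} proves Theorem~\ref{THM:main} and Corollary~\ref{COR:cover}. Section~\ref{sec:parallel} proves Theorem~\ref{THM:parallel}. The upper bounds are in Section~\ref{sec:upper}, and open questions are in Section~\ref{sec:OQ}.

\section{Definitions}\label{sec:defs}

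Logarithms are binary. The size $|C|$ of a circuit with fan-in two is its number of inputs and gates. We write $\avg$ for a uniform average.

\subsection{Games and Covers}

\begin{definition}[value]
The \emph{value} of a nonnegative matrix $M$ is
\[
\val(M)=\max_p\min_j\sum_i p_iM(i,j)=\min_u\max_i\sum_j u_jM(i,j),
\]
where $p$ and $u$ range over distributions on rows and on columns. A strategy is \emph{$\eps$-optimal} if it guarantees the value up to an additive $\eps$.
\end{definition}

Repeating a row or a column does not change the value. We use this to encode strategies by strings of a fixed length: a string that encodes no strategy is read as some fixed strategy.

A \emph{fractional cover} is a vector $x\ge0$ with $\sum_ix_iM(i,j)\ge1$ for all $j$. Let $\tau^*(M)$ be the least possible value of $\sum_ix_i$, or $\infty$ if there is no cover. Rescaling $p$ shows that $\tau^*(M)=1/\val(M)$.

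The tensor power $M^{\otimes k}$ has entries $\prod_{s=1}^kM(i_s,j_s)$. If $C$ describes $M$, then a circuit $C^{\otimes k}$ of size at most $k(|C|+1)$ describes $M^{\otimes k}$.

\begin{observation}\label{obs:tensor}
For a nonnegative matrix $M$, we have $\val(M^{\otimes k})=\val(M)^k$.
\end{observation}
\begin{proof}
If either player uses $k$ independent copies of an optimal strategy, the expected payoff against any tuple is a product of $k$ nonnegative factors. For the row player each factor is at least $\val(M)$. For the column player each is at most $\val(M)$.
\end{proof}

\subsection{Approximate Counting}

Let $\#D$ be the number of satisfying assignments of a circuit $D$. The promise problem $\SSE$ asks, given $D$ and an integer $m\ge1$, to distinguish $\#D\ge m$ from $\#D\le m/2$. The class $\prSBP$ consists of the promise problems that reduce to $\SSE$ \cite{BGM06,HV25}. Queries with $m=1$ decide satisfiability.

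\begin{lemma}[{\cite[Section~3.1]{HV25}}]\label{lem:count}
Given $D$ and $\zeta>0$, a deterministic algorithm with an $\SSE$ oracle finds a number between $\#D$ and $(1+\zeta)\#D$ in time $\poly(|D|,1/\zeta)$.
\end{lemma}

\begin{theorem}[\cite{Sto85}]\label{thm:stock}
Let $R(x,y)$ be a predicate in $\PH$, where $|y|$ is polynomially bounded in $|x|$. Some language in $\PH$ accepts $(x,m)$ whenever at least $m$ strings $y$ satisfy $R(x,y)$, and rejects it whenever at most $m/2$ do.
\end{theorem}

\subsection{Other Known Results}

\begin{theorem}[\cite{FIKU08}, using \cite{LN93}]\label{thm:inPSPACE}
$\GV_2$ can be solved in polynomial space.
\end{theorem}

\begin{theorem}[\cite{Lov75}]\label{thm:greedy}
For a Boolean matrix with $2^n$ columns, $\tau^*\le\tau\le(n+1)\tau^*$.
\end{theorem}

\begin{theorem}[\cite{Raz87,Smo87}]\label{thm:RS}
There is an absolute constant $c_1$ with the following property. Suppose that a circuit of depth $D$, with $S\ge2$ AND, OR, and XOR gates of unbounded fan-in, decides whether the number of ones among $K$ bits is divisible by $3$. Then $(c_1\log S)^D\ge\sqrt K/c_1$.
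\end{theorem}

\section{$\GV$ is $\PSPACE$-Complete}\label{sec:hard}

In this section we prove Theorem~\ref{THM:main}. We first isolate what we need from the sum-check protocol. We then turn it into a packing program, turn the program into a Boolean game, and amplify the gap.

Throughout, $\F$ is a field of size $q$, where $q$ is a power of $2$.

\subsection{Claim Systems}

We view the strings in $\F^{\le m}$ as the nodes of a tree. The root is the empty string, the children of $z$ are the strings $zr$ for $r\in\F$, and the leaves are the strings of length $m$. Let $\mathcal G_d$ be the set of univariate polynomials over $\F$ of degree at most $d$, where $d<q$.

\begin{definition}[claim system]
A \emph{claim system} of depth $m$ and degree $d$ consists of a \emph{true value} $t(z)\in\F$ for every node $z$, and a map $\kappa_z\colon\mathcal G_d\to\F$ for every inner node $z$. We require that for every inner node $z$ there is $g_z\in\mathcal G_d$ such that
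\[
g_z(r)=t(zr)\ \text{ for all } r\in\F,\qquad\text{and}\qquad \kappa_z(g_z)=t(z).
\]
\end{definition}

The next lemma restates Shen's version \cite{She92} of the protocol. Define two operations on $\F$:
\[
\forall(\alpha,\beta)=\alpha\beta,\qquad \exists(\alpha,\beta)=\alpha+\beta-\alpha\beta .
\]
Let $f\in\F[X_1,\dots,X_\ell]$ and $Q=(Q_1,\dots,Q_\ell)\in\{\forall,\exists\}^\ell$. Combine the values of $f$ on $\bits^\ell$ by $Q_\ell$ along the last coordinate, then by $Q_{\ell-1}$ along the previous one, and so on. Denote the result by $Q(f)\in\F$.

\begin{lemma}\label{lem:shen}
Let $f$ have degree at most $d$ in each variable, where $2\le d<q$. There is a claim system of depth $m=\ell(\ell+3)/2$ and degree $d$ with $t(\rt)=Q(f)$. Its leaf values have the form $t(z)=f(\pi(z))$. The maps $\pi$ and $\kappa_z$ do not depend on $f$, and can be computed from $Q$ and $z$ in time $\poly(\ell,d,q)$.
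\end{lemma}

\begin{proof}
For a polynomial $h$, define the operators
\[
\mathsf Q_i\,h=Q_i\bigl(h|_{X_i=0},\,h|_{X_i=1}\bigr),\qquad
\mathsf L_i\,h=(1-X_i)\,h|_{X_i=0}+X_i\,h|_{X_i=1}.
\]
Write the word
\[
\mathsf Q_1\mathsf L_1\;\mathsf Q_2\mathsf L_1\mathsf L_2\;\cdots\;\mathsf Q_\ell\mathsf L_1\cdots\mathsf L_\ell
\]
as $O_1\cdots O_m$, and let $i_j$ be the index of the variable on which $O_j$ acts. Put $h_m=f$ and $h_{j-1}=O_jh_j$.

The operator $\mathsf L_i$ makes the degree in $X_i$ at most $1$ and raises no other degree. Hence $\mathsf Q_i$ is always applied to a multilinear polynomial in $X_1,\dots,X_i$, and its result has degree at most $2$ in each variable. So every $h_j$ has degree at most $d$ in each variable. Since $\mathsf L_i$ preserves the values on $\bits^\ell$, the polynomial $h_0$ is the constant $Q(f)$.

Let $\pi(\rt)=0\in\F^\ell$. For $z\in\F^j$ with $j<m$, obtain $\pi(zr)$ from $\pi(z)$ by setting coordinate $i_{j+1}$ to $r$. Put $t(z)=h_{|z|}(\pi(z))$. Then $r\mapsto t(zr)$ is a restriction of $h_{j+1}$ to one variable, so it is a polynomial $g_z\in\mathcal G_d$. Finally, for $z\in\F^j$ put
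\[
\kappa_z(g)=
\begin{cases}
Q_i\bigl(g(0),g(1)\bigr) & \text{if } O_{j+1}=\mathsf Q_i,\\
(1-\pi(z)_i)\,g(0)+\pi(z)_i\,g(1) & \text{if } O_{j+1}=\mathsf L_i .
\end{cases}
\]
Evaluating $h_j=O_{j+1}h_{j+1}$ at $\pi(z)$ gives $t(z)=\kappa_z(g_z)$.
\end{proof}

\subsection{The Packing Program}

Fix a claim system of depth $m\ge1$ and degree $d\ge1$, with $q\ge2md$. The variables of the program are indexed by \emph{moves}. Every move sits at a node and makes a \emph{claim}.
\begin{itemize}
\item At an inner node $z$ there is a move $(z,g)$ for each $g\in\mathcal G_d$. Its claim is $\kappa_z(g)$. At the root we keep only the moves whose claim is $1$.
\item At a leaf $z$ there is a single move. Its claim is $t(z)$.
\end{itemize}
The constraints are indexed by \emph{tests}. Every test \emph{catches} some moves.
\begin{itemize}
\item For a node $z$, the test $[z]$ catches all moves at $z$.
\item For an inner node $z$ and $r,a\in\F$, the test $[z,r,a]$ catches the moves $(z,g)$ with $g(r)\ne a$, and the moves at $zr$ whose claim is $a$.
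\end{itemize}
Let $B(\theta,\mu)=1$ if the test $\theta$ catches the move $\mu$, and $B(\theta,\mu)=0$ otherwise. Note that $B$ depends on the true values only at the leaves. Let $|\mu|$ be the length of the node at which $\mu$ sits. The program is
\[
\OPT=\max\Bigl\{\ \sum_\mu q^{-|\mu|}y_\mu \ :\ y\ge0,\ \ \sum_\mu B(\theta,\mu)\,y_\mu\le1\ \text{ for every test }\theta\ \Bigr\}.
\]

\begin{lemma}\label{lem:LP}
If $t(\rt)=1$, then $\OPT=m+1$. Otherwise $\OPT\le m+\frac12$.
\end{lemma}

\begin{proof}
For a feasible $y$, let $\mass(z)$ be the sum of $y_\mu$ over the moves at $z$, and let $\slack(z)=1-\mass(z)$. The test $[z]$ gives $\slack(z)\ge0$. Define $\rest(z)=0$ at the leaves, and
\[
\rest(z)=\avg_{r\in\F}\bigl(\slack(zr)+\rest(zr)\bigr)
\]
at the inner nodes. Thus $\rest(z)$ is the expected total slack on a random path strictly below $z$. The objective equals
\begin{equation}\label{eq:obj}
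\sum_{j=0}^m\ \avg_{z\in\F^j}\mass(z)=m+1-\slack(\rt)-\rest(\rt).
\end{equation}
In particular, $\OPT\le m+1$.

\paragraph{Completeness.}
Suppose $t(\rt)=1$. Put $y_\mu=1$ on the moves $(z,g_z)$ and on the moves at the leaves, and $y_\mu=0$ elsewhere. The move $(\rt,g_{\rt})$ exists because its claim is $t(\rt)=1$. Every node $z$ now has one chosen move, and its claim is $t(z)$. The test $[z,r,a]$ catches the chosen move at $z$ exactly when $t(zr)\ne a$. It catches the chosen move at $zr$ exactly when $t(zr)=a$. So $y$ is feasible, and its objective is $m+1$.

\paragraph{Soundness.}
Suppose $t(\rt)\ne1$, and let $y$ be feasible. Let $\lie(z)$ be the sum of $y_\mu$ over the moves at $z$ whose claim is not $t(z)$. We descend the tree using the potential
\[
\varphi(z)=\rest(z)-\lie(z).
\]

Fix an inner node $z$. For $r\in\F$, let $P(r)$ be the sum of $y_{(z,g)}$ over the moves with $g(r)\ne t(zr)$. If the claim of $(z,g)$ is not $t(z)$, then $g\ne g_z$. Hence $g(r)\ne g_z(r)=t(zr)$ for all but at most $d$ values of $r$. As $\lie(z)\le1$, we get
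\begin{equation}\label{eq:spread}
\avg_r P(r)\ge\Bigl(1-\frac dq\Bigr)\lie(z)\ge\lie(z)-\frac dq .
\end{equation}
The test $[z,r,t(zr)]$ gives $P(r)+\mass(zr)-\lie(zr)\le1$, that is,
\begin{equation}\label{eq:test}
\slack(zr)+\lie(zr)\ge P(r).
\end{equation}
By the definition of $\rest(z)$, and then by \eqref{eq:test} and \eqref{eq:spread},
\[
\avg_r\varphi(zr)=\rest(z)-\avg_r\bigl(\slack(zr)+\lie(zr)\bigr)\le\varphi(z)+\frac dq .
\]
So some child of $z$ has potential at most $\varphi(z)+d/q$.

Start at the root and move to such a child $m$ times. We reach a leaf, where $\rest$ and $\lie$ both vanish. Therefore
\[
0\le\varphi(\rt)+\frac{md}q\le\varphi(\rt)+\frac12 .
\]
Every move at the root claims $1\ne t(\rt)$, so $\lie(\rt)=1-\slack(\rt)$. It follows that $\slack(\rt)+\rest(\rt)\ge\frac12$. By \eqref{eq:obj}, the objective is at most $m+\frac12$.
\end{proof}

\subsection{From the Program to a Boolean Game}

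Define a Boolean matrix $G$. A row is a pair $(\theta,s)$ and a column is a pair $(\mu,s')$, where $\theta$ is a test, $\mu$ is a move, and $s,s'\in\F^m$. The entry is $1$ if and only if $\theta$ catches $\mu$ and the strings $s,s'$ agree in their first $m-|\mu|$ coordinates. Rows and columns can be encoded by
\[
n_0=O\bigl((m+d)\log q\bigr)
\]
bits.

\begin{lemma}\label{lem:game}
$\val(G)=q^{-m}/\OPT$.
\end{lemma}

\begin{proof}
Let $\widetilde G(\theta,\mu)=B(\theta,\mu)\,q^{|\mu|-m}$. Suppose that one of the players chooses the string in $\F^m$ uniformly and independently of everything else. Then the expected payoff of $\theta$ against $\mu$ is $\widetilde G(\theta,\mu)$, whatever string the opponent chooses. So each player can guarantee $\val(\widetilde G)$ in $G$, and $\val(G)=\val(\widetilde G)$.

For a distribution $u$ on moves, put
\[
\lambda(u)=\max_\theta\sum_\mu B(\theta,\mu)\,q^{|\mu|}u_\mu .
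\]
This is positive, since every move is caught by some test. We have $\val(\widetilde G)=q^{-m}\min_u\lambda(u)$.

Given $u$, the vector $y_\mu=q^{|\mu|}u_\mu/\lambda(u)$ is feasible and has objective $1/\lambda(u)$. Conversely, given an optimal $y$, the vector $u_\mu=q^{-|\mu|}y_\mu/\OPT$ is a distribution with $\lambda(u)\le1/\OPT$. Hence $\min_u\lambda(u)=1/\OPT$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $k\ge1$ and $v=\bigl(q^{-m}/(m+\frac12)\bigr)^k$.
\begin{itemize}
\item If $t(\rt)\ne1$, then $\val(G^{\otimes k})\ge v$.
\item If $t(\rt)=1$, then $\val(G^{\otimes k})\le v/2^{k/(2m+1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:game} and Observation~\ref{obs:tensor}, $\val(G^{\otimes k})=(q^{-m}/\OPT)^k$. Apply Lemma~\ref{lem:LP}. For the second item, note that $(m+1)/(m+\frac12)=1+1/(2m+1)$, and that $(1+1/x)^x\ge2$ for $x\ge1$.
\end{proof}

\subsection{Completing the Reduction}

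\begin{theorem}[Theorem~\ref{THM:main}, restated]
Let $0<\delta\le1$ and $1+1/|C|\le\gamma\le2^{|C|^{1-\delta}}$. Then $\GV_\gamma$ is $\PSPACE$-complete.
\end{theorem}

\begin{proof}
For membership, map $(C,v)$ to $(C^{\otimes|C|},v^{|C|})$. By Observation~\ref{obs:tensor} the gap becomes at least $2$, so Theorem~\ref{thm:inPSPACE} applies.

For hardness, take a quantified formula $Q_1x_1\cdots Q_\ell x_\ell\;\psi$, where $\psi$ is a 3-CNF formula with $e\ge1$ clauses. Deciding whether such a formula is false is $\PSPACE$-complete \cite{SM73}. Put $d=3e$ and $m=\ell(\ell+3)/2$. Let $q$ be the least power of $2$ with $q\ge2md$. As $q$ is polynomially bounded, the field can be constructed by exhaustive search.

Replace the literals $x_i$ and $\neg x_i$ by $X_i$ and $1-X_i$. Replace a clause with literals $\alpha_1,\alpha_2,\alpha_3$ by $1-(1-\alpha_1)(1-\alpha_2)(1-\alpha_3)$. Let $f$ be the product over all clauses. Then $f$ has degree at most $d$ and agrees with $\psi$ on $\bits^\ell$. So $Q(f)=1$ if the formula is true, and $Q(f)=0$ otherwise.

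Take the claim system of Lemma~\ref{lem:shen} and its game $G$. To compute an entry of $G$, it suffices to evaluate the maps $\kappa_z$ and $\pi$, a polynomial $g$, and the polynomial $f$. Thus we can construct a circuit $C_0$ for $G$ in polynomial time. Put
\[
k=\Bigl\lceil\bigl((2m+1)(|C_0|+1)\bigr)^{1/\delta}\Bigr\rceil,\qquad C=C_0^{\otimes k},
\]
and take $v$ from Lemma~\ref{lem:gap}. Since $k^\delta\ge(2m+1)(|C_0|+1)$, we have
\[
\frac{k}{2m+1}\ge k^{1-\delta}(|C_0|+1)\ge|C|^{1-\delta}.
\]
By Lemma~\ref{lem:gap}, a false formula gives $\val(C)\ge v$, and a true one gives $\val(C)\le v/\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:cover}]
We use Theorem~\ref{thm:greedy} and $\tau^*=1/\val$. If $\tau(C)\le K$, then $\val(C)\ge1/K$. If $\tau(C)\ge2(n+1)K$, then $\val(C)\le1/(2K)$. So the problem reduces to $\GV_2$.

For hardness, apply Theorem~\ref{THM:main} with the factor $\gamma'=2^{|C|^{1-\delta/2}}$, and put $K=(n+1)/v$. If $\val(C)\ge v$, then $\tau(C)\le K$. If $\val(C)\le v/\gamma'$, then $\tau(C)\ge\gamma'K/(n+1)$. This is at least $\gamma K$ once $|C|$ exceeds a constant, and smaller instances can be solved directly.
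\end{proof}

\section{A Lower Bound for Parallel Algorithms}\label{sec:parallel}

In this section we prove Theorem~\ref{THM:parallel}. The input enters the game only through the leaf values, and these can be made affine functions of it over $\F_2$. The reduction can therefore be carried out by two layers of gates. It remains to apply the reduction to a function that is hard even with XOR gates.

\begin{proof}[Proof of Theorem~\ref{THM:parallel}]
Let $c_0>0$ be a small constant, and put
\[
\ell=\bigl\lfloor c_0\,(n^\delta/\log n)^{1/4}\bigr\rfloor,\qquad m=\ell(\ell+3)/2,\qquad d=2,\qquad k=(2m+1)\lceil n^{1-\delta}\rceil .
\]
Let $q$ be the least power of $4$ with $q\ge2md$. Then $\F$ contains an element $\omega$ of multiplicative order $3$.

For an input $x=(x_u)_{u\in\bits^\ell}$ of $K=2^\ell$ bits, define the multilinear polynomial
\[
f_x(X)=\sum_{u\in\bits^\ell}\bigl(1+(\omega-1)x_u\bigr)\prod_{i:\,u_i=1}X_i\prod_{i:\,u_i=0}(1-X_i).
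\]
It satisfies $f_x(u)=\omega^{x_u}$ for $u\in\bits^\ell$. Take $Q=(\forall,\dots,\forall)$. Then $Q(f_x)=\prod_u\omega^{x_u}$, which equals $1$ if and only if the number of ones in $x$ is divisible by $3$.

Let $G_x$ be the game of the claim system given by Lemma~\ref{lem:shen}. The strategies of $G_x^{\otimes k}$ have length
\[
kn_0=O\bigl(\ell^4\,n^{1-\delta}\log n\bigr)=O(c_0^4\,n),
\]
which is at most $n$ for a small enough $c_0$. By repeating rows and columns, we obtain a $2^n\times2^n$ matrix $M_x$ of the same value. Take $v$ from Lemma~\ref{lem:gap}; it does not depend on $x$. If the number of ones in $x$ is divisible by $3$, then $\val(M_x)\le v/2^{n^{1-\delta}}$. Otherwise $\val(M_x)\ge v$.

Now consider how $M_x$ depends on $x$. The sets of moves and tests do not depend on it. Every entry of $G_x$ is either a constant or the truth value of an equation $f_x(\pi(z))=a$, where the leaf $z$ and the element $a$ are determined by the position of the entry. In a basis of $\F$ over $\F_2$, this equation is a system of $\log q$ affine equations in the bits of $x$. Hence every entry of $M_x$ is a constant or an AND of at most $k\log q\le n$ affine conditions. So $M_x$ is computed from $x$ in depth $2$ by at most $4^n(n+1)$ gates.

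Compose this circuit with a circuit of depth $D$ as in the statement. The result has depth at most $D+2$ and $2^{O(n^c)}$ gates. After a negation, it decides whether the number of ones in $x$ is divisible by $3$. By Theorem~\ref{thm:RS},
\[
(D+2)\cdot O(\log n)\ge\ell/2-O(1).
\]
Thus $D=\Omega(\ell/\log n)=\Omega\bigl(n^{\delta/4}/\log^{5/4}n\bigr)$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

In this section we prove Theorem~\ref{THM:upper} and Proposition~\ref{PROP:PH}. We write $M$ for the matrix described by $C$.

\subsection{Finding a Point of Nearly Average Cost}

The following lemma is a weighted form of the descent in \cite[Section~3.3]{HV25}.

\begin{lemma}\label{lem:descent}
Suppose we are given circuits that compute positive integers $w(y)$ and $c(y,x)$ in binary, for $x,y\in\bits^n$. Let $\cost(y)=\sum_xc(y,x)$, and let $0<\xi\le1$. A deterministic algorithm with an $\SSE$ oracle finds $y^*$ such that
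\[
\cost(y^*)\le(1+\xi)\,\frac{\sum_yw(y)\cost(y)}{\sum_yw(y)}.
\]
Its running time is polynomial in the sizes of the circuits and $1/\xi$.
\end{lemma}

\begin{proof}
For a prefix $\sigma$, let $R(\sigma)$ be the ratio above with both sums restricted to the strings $y$ that extend $\sigma$. Its numerator counts the triples $(y,x,u)$ in which $y$ extends $\sigma$ and $u$ is an integer with $0\le u<w(y)c(y,x)$. Its denominator counts pairs in the same way. By Lemma~\ref{lem:count} with $\zeta=\xi/(4n)$, we can estimate $R(\sigma)$ within a factor of $1+\zeta$ in either direction.

Start with the empty prefix. Given $\sigma$, move to whichever of $\sigma0$ and $\sigma1$ has the smaller estimate. Since $R(\sigma)$ is a convex combination of $R(\sigma0)$ and $R(\sigma1)$, this step multiplies $R$ by at most $(1+\zeta)^2$. After $n$ steps we have a string $y^*$, and $R(y^*)=\cost(y^*)$. The total factor is at most $(1+\zeta)^{2n}\le e^{\xi/2}\le1+\xi$.
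\end{proof}

\subsection{Solving Games Using a $\prSBP$ Oracle}

\begin{proof}[Proof of Theorem~\ref{THM:upper}]
Put $h=\lceil4/\eps\rceil$, $\eta=1/h$, $\xi=\eta^2/4$, and $T=2nh^2$. The algorithm builds lists of rows $i_1,\dots,i_T$ and columns $j_1,\dots,j_T$. After $t$ rounds, define
\[
a_t(i)=\prod_{s\le t}\bigl(1+\eta M(i,j_s)\bigr),\qquad
b_t(j)=\prod_{s\le t}\bigl(1+\eta(1-M(i_s,j))\bigr),
\]
and put $A_t=\sum_ia_t(i)$ and $B_t=\sum_jb_t(j)$. Round $t+1$ applies Lemma~\ref{lem:descent} twice.
\begin{enumerate}
\item Choose $j_{t+1}$, using the weights $b_t(j)$ and the costs $\sum_ia_t(i)\bigl(1+\eta M(i,j)\bigr)$.
\item Choose $i_{t+1}$, using the weights $a_t(i)$ and the costs $\sum_jb_t(j)\bigl(1+\eta(1-M(i,j))\bigr)$.
\end{enumerate}
After multiplication by $h^{t+1}$, all weights and summands are positive integers computed by circuits of polynomial size. So the lemma applies.

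Let $\nu=\sum_{i,j}a_t(i)b_t(j)M(i,j)/(A_tB_t)$. The weighted average cost is $A_t(1+\eta\nu)$ in the first step, and $B_t(1+\eta(1-\nu))$ in the second. The costs of the chosen strings are $A_{t+1}$ and $B_{t+1}$. Therefore
\[
A_{t+1}B_{t+1}\le(1+\xi)^2(1+\eta\nu)\bigl(1+\eta(1-\nu)\bigr)A_tB_t\le e^{2\xi+\eta}A_tB_t .
\]
As $A_0B_0=4^n\le e^{2n}$, we obtain $A_TB_T\le e^{2n+T(2\xi+\eta)}$.

Put
\[
U=\max_i\ \avg_{s\le T}M(i,j_s),\qquad L=\min_j\ \avg_{s\le T}M(i_s,j).
\]
Then $L\le\val(M)\le U$. Also $A_T\ge(1+\eta)^{TU}$ and $B_T\ge(1+\eta)^{T(1-L)}$. Taking logarithms and dividing by $T$ gives
\[
(1+U-L)\ln(1+\eta)\le\frac{2n}T+2\xi+\eta=\eta\Bigl(1+\frac{3\eta}2\Bigr).
\]
Since $\ln(1+\eta)\ge\eta/(1+\eta)$, it follows that
\[
1+U-L\le(1+\eta)\Bigl(1+\frac{3\eta}2\Bigr)\le1+4\eta\le1+\eps .
\]
So the uniform distributions on the two lists are $\eps$-optimal, and $U\le\val(M)+\eps$. The integer $TU$ is found with at most $T$ satisfiability queries.
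\end{proof}

\subsection{Exponential Factors in the Polynomial Hierarchy}

We run the threshold procedure of Kuhn and Wattenhofer \cite{KW05} with approximate counts.

\begin{proof}[Proof of Proposition~\ref{PROP:PH}]
Let $k=\lceil4/\eps\rceil$ and $\rho=2^{\lceil n/k\rceil}$. We may assume that $n$ is large. We may also assume that no column is all zero, since this can be checked in $\PH$ and implies $\val(M)=0$.

We build a fractional cover. Initially all rows have weight $0$, and $W$ is the set of all columns. For $a=k,\dots,0$, let $S$ be the set of all rows, and do the following for $b=k,\dots,0$.
\begin{enumerate}
\item Shrink $S$. Keep each of its rows that has at least $\rho^a$ ones in $W$, and drop each that has at most $\rho^a/2$.
\item Add $2\rho^{-b}$ to the weight of every row in $S$.
\item Shrink $W$. Drop each of its columns that has at least $\rho^b$ ones in $S$, and keep each that has at most $\rho^b/2$.
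\end{enumerate}
The intermediate cases are decided by Theorem~\ref{thm:stock}. There are constantly many iterations, so membership in each of the sets $S$ and $W$ is a predicate in $\PH$.

Two invariants hold at the start of iteration $(a,b)$.
\begin{itemize}
\item Every column in $W$ has fewer than $\rho^{b+1}$ ones in $S$. This is trivial for $b=k$, and otherwise follows from the preceding step~3.
\item Every row has fewer than $\rho^{a+1}$ ones in $W$. This is trivial for $a=k$. After iteration $(a,0)$, the rows that remain in $S$ have no ones in $W$, and the dropped rows have fewer than $\rho^a$. This gives the invariant for $a-1$.
\end{itemize}
At the end no row has a one in $W$, so $W$ is empty. Every column was covered with weight at least $1$ when it was dropped. Hence the total weight $X$ is at least $\tau^*$.

Consider step~2 of iteration $(a,b)$. Counting the ones in $S\times W$ gives $|S|\rho^a/2\le|W|\rho^{b+1}$. Summing the covering constraints over $W$ gives $|W|\le\rho^{a+1}\tau^*$. So the weight added in this step is
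\[
2\rho^{-b}|S|\le4\rho^{1-a}|W|\le4\rho^2\tau^* .
\]
Thus $\tau^*\le X\le4(k+1)^2\rho^2\tau^*$.

By Theorem~\ref{thm:stock}, a polynomial-time algorithm with a $\PH$ oracle approximates the size of each set $S$, and hence $X$, within a constant factor. This determines $\val(M)=1/\tau^*$ within a factor of $O(k^2\rho^2)=O(k^22^{\eps n/2})$, which is less than $2^{\eps n}$.
\end{proof}

\section{Discussion and Further Research}\label{sec:OQ}

\paragraph{Some Unresolved Bounds}
\begin{enumerate}
\item What is the parallel time needed to approximate a positive linear program within a constant factor? Theorem~\ref{THM:parallel} loses in two places: the claim system has depth quadratic in $\ell$, and the tensor power squares this again. Can the bound be raised to $(\log N)^{1-o(1)}$?

\item Tensor powers do not preserve the number of constraints in which a variable occurs. So our proof says nothing about the maximum matching in a graph. Is approximating its size within a constant factor $\PSPACE$-hard for succinct graphs? Does it need superconstant depth for explicit ones?

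\item Theorem~\ref{THM:main} and Proposition~\ref{PROP:PH} leave out factors such as $2^{n/\log n}$. What is the complexity of the problem there?
\end{enumerate}

\paragraph{Sampling and Sparse Strategies.}
The algorithm of Theorem~\ref{THM:upper} fixes one strategy per round, so each round can be described by a short string. The algorithm of \cite{LN93} changes exponentially many weights per round, and each round refers to the previous one. Theorem~\ref{THM:main} shows that this difference is unavoidable unless $\PSPACE=\PH$. It would be interesting to know how the complexity changes between the two regimes, for instance for values near $2^{-\log^2n}$.

\end{document}
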